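\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\power}[1]{[\![#1]\!]}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
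\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Comparison of Morava $E$-theories\\ in higher cohomological degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Torii recovered the $n$th Morava $E$-cohomology of a spectrum $X$ as the
invariants of the $(n+1)$st stabilizer group in a coefficient extension
$\B^*(X)$. We compute the higher cohomology of this action. For the norm
one subgroup it is an exterior algebra on $n$ generators, modulo the
maximal ideal at every prime and integrally at odd primes. We deduce that
$L_{K(n)}L_{K(n+1)}S^0\simeq L_{K(n)}(S^0\vee S^{-1})$ if and only if
$p\ge n+2$.
\end{abstract}

\section{Introduction}

This note extends the main theorem of \cite{Torii2} from degree zero to all
cohomological degrees. Throughout, $p$ is a prime and $n\ge 1$. Chromatic
homotopy theory assembles a finite $p$-local spectrum from its
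localizations at the Morava $K$-theories, and two adjacent layers of the
sphere are glued along $L_{K(n)}L_{K(n+1)}S^0$. Hopkins' chromatic
splitting conjecture \cite[Conjecture~4.2]{Hovey} predicts an equivalence
\begin{equation}\label{eq:csc}
 L_{K(n)}L_{K(n+1)}S^0\simeq L_{K(n)}(S^0\vee S^{-1}).
\end{equation}

Torii compares the two heights by a generalized Chern character
$E_{n+1}^*(X)\to\B^*(X)$, whose target is a coefficient extension of
$E_n^*(X)$ with commuting actions of the stabilizer groups $S_n$ and
$S_{n+1}$. The residue field $L$ of $\B^0$ is an infinite Galois extension
of a local field $\F((u_n))$. His main theorem is the isomorphism
\[ E_n^*(X)\cong H^0(S_{n+1};\B^*(X)). \]
The higher cohomology of $S_{n+1}$ governs (\ref{eq:csc}); see
\cite{Torii3}. Let $\det:S_{n+1}\to\Z_p^\times$ be the reduced norm and
$G$ its kernel. Let $\zeta:S_{n+1}\to\Z_p^\times/\mathrm{torsion}\cong\Z_p$
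be the induced homomorphism.

For $n=1$, the equivalence (\ref{eq:csc}) holds at odd primes
\cite{SY,GHM} and fails at $p=2$ \cite{Beaudry,BGH}. Barthel, Mann, Ray,
Schlank, Senger, Weinstein and Zhou \cite{BMR} computed, for all $p$ and
$n$, the cohomology of $G$ with coefficients in the \emph{completion}
$\hL$ of $L$. They deduced that the right side of (\ref{eq:csc}) is a
retract of the left side when $p-1\nmid n$. They also conjectured a
refinement of (\ref{eq:csc}) for $p\ge n+2$, the half sphere conjecture.
For $p\ge n+3$, the equivalence (\ref{eq:csc}) and the formula
$H^*_c(S_{n+1};L)=\Lambda(\zeta)$ are the coheight one case of the results
of OpenAI in \cite{O1}. For $p=3$ and $n=2$, the paper \cite{O2} finds that
$H_c^*(S_3;L)$ has dimension four and that (\ref{eq:csc}) fails.
Counterexamples to weak chromatic splitting at heights $p$ and $p+1$ are
given in \cite{O3}. Our main theorem treats all heights.

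\begin{theoremA}[Theorem~\ref{thm:A}]
\leavevmode
\begin{enumerate}
\item If $p$ is odd, then $\mathcal H^*=H^*_c(G;\B^0)$ is an exterior
algebra over $E_n^0$ on $n-1$ generators of degree $1$ and one generator of
degree $n+1$. For every spectrum $X$ there is a natural isomorphism
\[ \mathcal H^*\otimes_{E_n^0}E_n^*(X)\cong H^*_c(G;\B^*(X)). \]
\item For any $p$, the natural map
$\Lambda(\zeta)\otimes E_n^*(X)\to H^*_c(S_{n+1};\B^*(X))$
is an isomorphism for all $X$ if and only if $p\ge n+2$.
\end{enumerate}
\end{theoremA}

It rests on a calculation over the residue field.

\begin{theoremB}[Theorem~\ref{thm:B}]
For all $p$ and $n$,
\[ H^*_c(G;L)\cong\Lambda_{\F}(x_1,\ldots,x_{n-1},e),
   \qquad |x_i|=1,\quad |e|=n+1. \]
The group $S_{n+1}$ acts on the $x_i$ by a character $\kappa$, which is the
reduction of $\det^{\pm1}$ modulo $p$, and on $e$ by $\kappa^{-n}$.
\end{theoremB}

The classes $x_i$ vanish over $\hL$. Their products obstruct
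(\ref{eq:csc}) at small primes, including those with $p-1\nmid n$. To state
this, let $Y$ be the half sphere, that is, the $\Z_p$-extension of
$L_{K(n+1)}S^0$ defined by $\zeta$.

\begin{theoremC}[Theorem~\ref{thm:C}]
The following are equivalent:
\begin{enumerate}
\item[(a)] $p\ge n+2$;
\item[(b)] the unit $S^0\to Y$ is a $K(n)$-equivalence;
\item[(c)] there is an equivalence {\rm(\ref{eq:csc})}.
\end{enumerate}
For odd $p$, the module $\pi_*L_{K(n)}(E_n\wedge Y)$ is free over
$\pi_*E_n$ of rank $\sum_{j\ge0}\binom{n}{j(p-1)}$.
\end{theoremC}

Thus the half sphere conjecture \cite[Conjecture~1.1.1]{BMR} holds,
including the boundary case $p=n+2$ not covered by \cite{O1}, and its bound
on $p$ is sharp at every height.

We use the calculation of $H_c^*(G;\hL)$ from \cite{BMR} as an input
(Theorem~\ref{thm:BMR}). To pass from $\hL$ to $L$, we prove finiteness of
cohomology at finite levels of $L$. The tools are the torsor of splittings
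of a connected--\'etale sequence, its transfer, a fixed extension class and
residue duality. This strategy appears in \cite{O1,O2}, in the ranges
stated above, and should be credited to those papers. The argument given
here needs no bound on $p$, allows $p$-torsion in $G$, and retains the
classes $x_i$. We use no result of \cite{O1,O2,O3}.

The sections are arranged as follows. In \S\ref{sec:fgl} we recall $L$ and
construct the torsor. In \S\ref{sec:coh} we collect facts on continuous
cohomology. In \S\ref{sec:decomp} we compare the perfection of $L$ with
$\hL$. Theorems~B, A and C are proved in \S\ref{sec:L}, \S\ref{sec:B} and
\S\ref{sec:top}, respectively.

\section{Formal group laws and $p$-divisible groups}\label{sec:fgl}

In this section we recall the field $L$ and show that its perfection is a
torsor under the Tate module of the Honda group.

Let $\F$ be a finite field containing $\mathbb F_{p^n}$ and
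$\mathbb F_{p^{n+1}}$. Write $q=|\F|=p^{nm}$, $W=W(\F)$ and
$\Gamma=\mathrm{Gal}(\F/\mathbb F_p)$. Let $H_h$ be the Honda law, with
$[p](X)=X^{p^h}$. For $h=n,n+1$, let $S_h$ be its automorphism group over
$\F$, let $G_h=\Gamma\ltimes S_h$, and let $E_h$ be the Morava $E$-theory
of $(H_h,\F)$. We put
\[ G=\ker(\det)\ \subset\ \tG=\ker(\zeta)\ \subset\ S_{n+1}. \]
Both groups have dimension $d=n^2+2n$. For odd $p$ we have
$\tG/G=\mu_{p-1}$.

Write $E_{n+1}^0=W\power{u_1,\ldots,u_n}$ and
$I_n=(p,u_1,\ldots,u_{n-1})$. Over $R=E_{n+1}^0/I_n=\F\power{u_n}$ the
universal deformation becomes a law $F_{n+1}$ with
\[ [p](X)=u_nX^{p^n}+_{F_{n+1}}X^{p^{n+1}}. \]
We use the following results of Gross and Torii
\cite{Gross,Torii1,Torii2}. Over $K=\F((u_n))$, the isomorphisms
$F_{n+1}\to H_n$ are represented by a field $L$, which is a totally
ramified Galois extension of $K$ with group $S_n$. The group $G_{n+1}$ acts
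on $L$ by transport of structure. The subgroup $S_{n+1}$ commutes with
$S_n$, and the tautological isomorphism $\Phi:F_{n+1}\to H_n$ is
equivariant for its trivial action on $H_n$.

The letter $U$ always denotes an open normal subgroup of $S_n$. Put
\[ L_r=L^{1/q^r},\qquad L_\infty=\bigcup_rL_r,\qquad \varphi(x)=x^q. \]
The map $\varphi$ is $\F$-linear and commutes with $S_n\times S_{n+1}$.
We call the fields $L_r^U=(L^U)^{1/q^r}$ \emph{stages}. Each is a local
field with residue field $\F$, on which $S_{n+1}$ acts continuously by
isometries. For a valued field $M$, we write $\m_M$ for the maximal ideal
of its valuation ring, and $M/\m$ for $M/\m_M$.

Let $\cG$ be the $p$-divisible group of $F_{n+1}$ over $R$. Over $L$, the
isomorphism $\Phi$ gives an exact sequence
$0\to H_n\to\cG_L\to\cG^{\mathrm{et}}\to0$, with $\cG^{\mathrm{et}}$
\'etale of height one.

\begin{lemma}\label{lem:etale}
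The group $\cG^{\mathrm{et}}$ is constant, and $S_{n+1}$ acts on its Tate
module through $\det$ or $\det^{-1}$.
\end{lemma}

The sign depends on conventions and will not matter.

\begin{proof}
Let $\mathcal Y$ be a one-dimensional $p$-divisible group over a perfect
local ring, and let $\mathbb D(\mathcal Y)$ be its contravariant
Dieudonn\'e module \cite{BBM}. The determinant of the Frobenius is $p$
times a unit. Dividing it by $p$ makes $\det\mathbb D(\mathcal Y)$ a unit
root crystal, and hence a $\Z_p$-local system $\mathbb L(\mathcal Y)$ of
rank one. For $H_h$ the determinant is $\pm p$ in the standard basis. Since
$\F\supset\mathbb F_{p^2}$, the system $\mathbb L(H_h)$ is constant, and
$S_h$ acts on it by the reduced norm.

The perfection of $R$ is henselian. So $\mathbb L(\cG)$ is constant, and
the action of $S_{n+1}$ on its sections can be read off at the closed
point. Over $L_\infty$, the system $\mathbb L(\cG)$ is equivariantly the
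tensor product of $\mathbb L(H_n)$ and the dual Tate module of
$\cG^{\mathrm{et}}$. This proves the lemma over $L_\infty$, which has the
same \'etale covers as $L$.
\end{proof}

Fix an isomorphism $\cG^{\mathrm{et}}\cong\mathbb Q_p/\Z_p$. Let
$Z_r\subset\cG_L[p^{mr}]$ be the fibre over $p^{-mr}$. It is a torsor under
$T_r=H_n[p^{mr}]$, a group scheme of order $q^r$ over $\F$.

\begin{lemma}\label{lem:torsor}
$Z_r=\Spec L_r$.
\end{lemma}

\begin{proof}
In the maximal ideal of an algebraic closure of $K$, choose elements $z_a$
with $z_1\ne0$, $[p](z_1)=0$ and $[p](z_{a+1})=z_a$. The Weierstrass
polynomials of $[p](X)/X^{p^n}$ and of $[p](X)-z_a$ are successively
Eisenstein. Therefore $[K(z_a):K]=p^{na}(p-1)p^{a-1}$. This is also the
degree of the subscheme of $\cG_K[p^a]$ lying over the generators of the
\'etale quotient. That subscheme is thus $\Spec K(z_a)$, and it stays
reduced over the separable extension $L$.

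It follows that $Z_r$ is reduced. As it has a single geometric point, it is
the spectrum of a purely inseparable extension of $L$ of degree $q^r$.
Since $[L:L^p]=p$, the only such extension is $L_r$.
\end{proof}

Let $T=\varprojlim T_r$, with transition maps $p^m$. A $T$-module means a
rational representation of this affine group scheme. The dual $A_r$ of the
coordinate ring of $T_r$ is a Frobenius algebra, and $T_r$-modules are the
same as $A_r$-modules. By Lemma~\ref{lem:torsor}, $T$ acts on the
$L$-algebra $L_\infty$.

\begin{proposition}\label{prop:T}
This action has the following properties.
\begin{enumerate}
\item Given $r$, for all small $U$ the stage $L_r^U$ is stable under $T$.
It is free of rank one over $L^U\otimes_\F A_r$, and its invariants are
$L^U$.
\item For one of the characters $\chi=\det^{\pm1}$, we have
$g(t\cdot x)=(\chi(g)t)\cdot g(x)$ for $g\in S_{n+1}$. In particular $G$
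commutes with $T$.
\item $t\cdot\varphi(x)=\varphi((p^mt)\cdot x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The torsor $Z_r$ descends to $L^U$ for small $U$. Its coordinate ring
is an invertible module over the Artinian ring $L^U\otimes A_r$, as one
sees after a base change that trivializes the torsor. Hence it is free.

(2) The element $g$ carries $Z_r$ to the fibre over
$\det(g)^{\pm1}p^{-mr}$, compatibly with translations by $T_r$.
Multiplication by $\det(g)^{\mp1}$ brings this fibre back to $Z_r$. The
composite is the unique extension of $g$ to $L_r$.

(3) The coaction is a ring homomorphism, so it commutes with $q$th powers.
The $q$th power Frobenius of $T$ is multiplication by $p^m$.
\end{proof}

We write $\kappa:S_{n+1}\to\mathbb F_p^\times$ for the reduction of
$\chi^{-1}$.

\begin{lemma}\label{lem:HT}
The ring $H^*(T;\F)$ is the exterior algebra on
$H^1(T;\F)=\Hom(T,\mathbb G_a)$, which has dimension $n-1$. Every
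$T$-module has vanishing cohomology above degree $n-1$, and $\F$ has an
injective resolution of length $n-1$.
\end{lemma}

\begin{proof}
If $n=1$, then $T$ is of multiplicative type and all $T$-modules are
injective. If $n\ge2$, the Serre dual of $H_n$ is a formal Lie group of
dimension $n-1$, with coordinate ring
$\varprojlim A_r\cong\F\power{y_1,\ldots,y_{n-1}}$. The $T$-modules are the
discrete modules over this ring, and the claims follow from the Koszul
complex.
\end{proof}

\begin{lemma}\label{lem:omega}
There is a nonzero $\omega\in\Omega^1_{L/\F}=L\,du_n$ such that
$g\omega=\kappa(g)\omega$ for all $g\in S_{n+1}$.
\end{lemma}

\begin{proof}
A generator of the Lie algebra of $T_1$ acts on $L_1$ as a nonzero
derivation $\partial$. By Proposition~\ref{prop:T}(2),
$g\partial g^{-1}=\chi(g)\partial$. Transport $\partial$ to $L$ by
$\varphi:L_1\cong L$, and let $\omega$ be the dual differential.
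\end{proof}

\section{Continuous cohomology}\label{sec:coh}

In this section we fix our cochain complexes, prove a duality lemma, and
set up two spectral sequences.

Let $H$ be a closed subgroup of $S_{n+1}$. The algebra $\F\power{H}$ is
Noetherian \cite{Lazard}, so $\F$ has a resolution $P_\bullet$ by finitely
generated free modules. It is continuously homotopy equivalent to the
completed bar resolution. Hence, for an inverse limit $N$ of discrete
$\F$-linear $H$-modules, there is a natural homotopy equivalence
\begin{equation}\label{eq:bar}
 C^\bullet(H;N)\simeq\Hom_{\F\power{H}}(P_\bullet,N),
\end{equation}
where the left side is the complex of continuous cochains (cf.\
\cite{SW}). In particular $H_c^j(H;N)$ is finite, or countable, whenever
$N$ is. This applies to stages, to their fractional ideals and quotients,
and to the completion $\hL$, all with the valuation topology.

For a union of stages, such as $L$, $L_\infty$ or $L_\infty^U$, and for its
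maximal ideal, we define $C^\bullet(H;-)$ as the \emph{direct limit over
the stages}. Then (\ref{eq:bar}) remains true. Lemma~\ref{lem:E2} will show
that this is the complex which occurs in topology.

The next lemma replaces Poincar\'e duality when there is $p$-torsion. The
use of a unitary group goes back to Venkov and Quillen; compare also
\cite{BCR}.

\begin{lemma}\label{lem:duality}
Let $H$ be $G$ or $\tG$, and let $N$ be any module over
$\mathcal R=\F\power{H}$.
\begin{enumerate}
\item If all $\Tor_j^{\mathcal R}(\F,N)$ are finite, so are all
$\Ext^j_{\mathcal R}(\F,N)$.
\item If $\Ext^j_{\mathcal R}(\F,N)=0$ for $j>d$, then
$\Ext^d_{\mathcal R}(\F,N)\cong\F\otimes_{\mathcal R}N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H'$ be an open normal uniform subgroup of $H$. By Lazard's theorem
\cite{Lazard,SW}, $H'$ is a Poincar\'e duality group of dimension $d$.
Therefore $\Ext^*_{\mathcal R}(\F,\mathcal R)$ is one-dimensional and lies
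in degree $d$. It is a trivial module, since the adjoint representation of
$H$ has determinant one.

Embed $H/H'$ in a unitary group $\mathbf U$, of dimension $b_0$ say. Let
$C$ be the $\F$-chain complex of a triangulation of $\mathbf U$ lifted from
the quotient by $H/H'$. It is a bounded complex of finite free
$\F[H/H']$-modules, and hence a perfect complex over $\mathcal R$. As
$\mathbf U$ is connected, $H$ acts trivially on its homology. Write
$B^b=H^b(\mathbf U;\F)$, so that
$\Ext^{d+b}_{\mathcal R}(C,\mathcal R)=B^b$ with trivial action. We obtain
two spectral sequences
\begin{align*}
 \Ext^a_{\mathcal R}(\F,N)\otimes B^b
   &\Longrightarrow\Ext^{a+b}_{\mathcal R}(C,N),\\
 \Tor_a^{\mathcal R}(\F,N)\otimes B^b
   &\Longrightarrow\Ext^{d+b-a}_{\mathcal R}(C,N).
\end{align*}
In case (1), the second shows that the abutment is finite in each degree.
In the first, the term $E_2^{a,0}$ supports no differential and receives
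differentials only from smaller values of $a$. So it is finite by induction
on $a$. In case (2), compare the two spectral sequences in total degree
$d+b_0$.
\end{proof}

We shall need to discard finite vector spaces in a way compatible with
direct limits. For an $\F$-vector space $N$, put
\[ \cS(N)=N^{\mathbb N}/\{\text{sequences taking finitely many values}\}. \]
The functor $\cS$ is exact, and $\cS(N)=0$ if and only if $N$ is finite.
For a stage $M$, put
\[ C(M)=C^\bullet(G;M),\qquad
   D(M)=C(M)^{\mathbb N}/\{\text{bounded sequences}\}. \]
Here a sequence of cochains is bounded if all its values lie in one
fractional ideal. The complex $D(M)$ is a differential graded module over
$C(M)$. We extend $D$ to unions of stages by direct limits.

\begin{lemma}\label{lem:D}
For a fractional ideal $\fa$ of a stage $M$, the natural map
\[ \cS(H_c^j(G;M/\fa))\longrightarrow H^jD(M) \]
is an isomorphism.
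\end{lemma}

\begin{proof}
The map sends a sequence of classes to a sequence of representing cochains.
The equivalence (\ref{eq:bar}) is natural for fractional ideals, so it
preserves boundedness. A subset of $M$ is bounded exactly when its image in
$M/\fa$ is finite. Thus $D(M)$ is homotopy equivalent to
$\cS(\Hom(P_\bullet,M/\fa))$. Now use the exactness of $\cS$.
\end{proof}

Let $\cX$ be either $C$ or $D$. The isomorphisms
$\varphi^r:L_r^U\cong L^U$ give
\begin{equation}\label{eq:loc}
 H^j\cX(L_\infty^U)=H^j\cX(L^U)[\varphi^{-1}],
\end{equation}
and likewise without $U$.

\begin{lemma}\label{lem:ss}
\leavevmode
\begin{enumerate}
\item There is a spectral sequence
\[ H^a_c(U;H^b\cX(L))\Longrightarrow H^{a+b}\cX(L^U), \]
compatible with $\varphi$. The same holds for the quotient complex
$\cX(L_\infty)/\cX(L)$, with abutment the cohomology of
$\cX(L_\infty^U)/\cX(L^U)$.
\item There is a spectral sequence
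\[ H^a(T;H^b\cX(L_\infty))\Longrightarrow H^{a+b}\cX(L), \]
whose edge map is induced by $L\subset L_\infty$. It is a spectral sequence
of $H^*(T;\F)$-modules, where this ring acts on the abutment through a ring
homomorphism $\theta:H^*(T;\F)\to H_c^*(G;L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $U'\subset U$, the normal basis theorem identifies $L_r^{U'}$ with
$L_r^U[U/U']$ as a topological $U/U'$-module. So the terms of $\cX(L)$ and
$\cX(L_\infty)$ are acyclic discrete $U$-modules, with invariants
$\cX(L^U)$ and $\cX(L_\infty^U)$. Take the hypercohomology spectral
sequence.

(2) By Proposition~\ref{prop:T}, $\cX(L_r^U)$ is, for small $U$, a complex
of free, hence injective, $A_r$-modules with invariants $\cX(L^U)$. In the
limit, the terms of $\cX(L_\infty)$ are $T$-acyclic with invariants
$\cX(L)$. Again take hypercohomology. The map $\theta$ is induced by the
unit $\F\to C(L_\infty)$, and the module structure comes from the
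$T$-equivariant action of $C(L_\infty)$ on $\cX(L_\infty)$.
\end{proof}

\begin{corollary}\label{cor:LH}
Suppose that $H^b\cX(L)\to H^b\cX(L_\infty)$ is surjective for all $b$.
Then any linear section of this map induces an isomorphism
\[ H^*(T;\F)\otimes_\F H^*\cX(L_\infty)\cong H^*\cX(L). \]
\end{corollary}

\begin{proof}
The group $T$ acts trivially on the image of $H^b\cX(L)$. So the $E_2$-term
in Lemma~\ref{lem:ss}(2) is a free $H^*(T;\F)$-module generated by the
column $a=0$. This column consists of permanent cycles.
\end{proof}

\section{Comparison of $L_\infty$ and $\hL$}\label{sec:decomp}

Our starting point is the following result, which is Theorem~D of
\cite{BMR} at height $n+1$, together with the perfectness statement that
precedes it there.

\begin{theorem}[{\cite{BMR}}]\label{thm:BMR}
The field $\hL$ is perfect. The group $H_c^j(G;\hL)$ is one-dimensional
over $\F$ for $j=0$ and $j=n+1$, and is zero otherwise. The quotient
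$S_{n+1}/G=\Z_p^\times$ acts on these groups through $\mathbb F_p^\times$.
\end{theorem}

In particular $L_\infty$ is a dense subfield of $\hL$. The goal of this
section is the following theorem.

\begin{theorem}\label{thm:decomp}
The map $H_c^*(G;L_\infty)\to H_c^*(G;\hL)$ is an isomorphism.
\end{theorem}

\begin{lemma}\label{lem:mhat}
$H_c^*(G;\m_{\hL})=0$. Hence
$H_c^*(G;\hL)\cong H_c^*(G;L_\infty/\m)$.
\end{lemma}

\begin{proof}
Let a power series $\sum a_is^i\in\F\power{s}$ act on $\m_{\hL}$ by
$x\mapsto\sum a_ix^{q^i}$. These operators are continuous and commute with
$G$. Since $\hL$ is perfect, $s$ acts bijectively. So $H_c^j(G;\m_{\hL})$
is a vector space over the uncountable field $\F((s))$. On the other hand,
$\hL/\m=L_\infty/\m$ is countable. By Theorem~\ref{thm:BMR} and the long
exact sequence, $H_c^j(G;\m_{\hL})$ is countable. It must be zero.
\end{proof}

We put $Q_U^j=H_c^j(G;L^U/\m)$. The main task is to prove that these groups
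are finite.

\begin{lemma}\label{lem:Qloc}
The group $Q_U^j[\varphi^{-1}]$ is finite. Hence the elements of $Q_U^j$
killed by a power of $\varphi$ form a subgroup of finite index.
\end{lemma}

\begin{proof}
Let $M=L_\infty^U$ and $M'=L_\infty^{U'}$ with $U'\subset U$. Choose an
integral element of $M'$ with nonzero trace, and take its $p$-power roots.
This gives integral elements $y\in M'$ whose traces have arbitrarily small
valuation. A cocycle of $U/U'$ with values in $\m_{M'}$ is therefore
$\mathrm{Tr}(y)$ times another such cocycle, for a suitable $y$.
Multiplication by $\mathrm{Tr}(y)$ kills cohomology in positive degrees. So
$\m_{M'}$ is acyclic.

Consequently $L_\infty/\m$ is $U$-acyclic with invariants $M/\m$, and there
is a spectral sequence
\[ H_c^a(U;H_c^b(G;L_\infty/\m))\Longrightarrow
   H_c^{a+b}(G;M/\m)=Q_U^{a+b}[\varphi^{-1}]. \]
Its terms are finite by Lemma~\ref{lem:mhat} and Theorem~\ref{thm:BMR}.
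\end{proof}

\begin{lemma}\label{lem:fitting}
Let $N$ be an $\F[\varphi]$-module with $N[\varphi^{-1}]$ finite. Suppose
that $\ker\varphi^{c+1}=\ker\varphi^c$ on $\cS(N)$ for some $c$. Then
$\cS(N)\to\cS(N)[\varphi^{-1}]$ is surjective.
\end{lemma}

\begin{proof}
By hypothesis, $\ker\varphi^{c+1}/\ker\varphi^c$ is finite on $N$. Let $N'$
be the image under $\varphi^c$ of the $\varphi$-power torsion of $N$. It
has finite index in $\varphi^cN$. The kernel of $\varphi$ on $N'$ has
finite dimension $\delta$, so each $N'_a=\ker(\varphi^a|N')$ is finite. The
map $\varphi:N'_{a+1}\to N'_a$ has cokernel of dimension at most $\delta$,
because $\dim N'_{a+1}\ge\dim N'_a$. Passing to the union gives
$\dim N'/\varphi N'\le\delta$. Thus $\varphi^cN/\varphi^{c+1}N$ is finite.
This means that $\varphi^c\cS(N)=\varphi^{c+1}\cS(N)$, which implies the
claim.
\end{proof}

\begin{proposition}\label{prop:onto}
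The map $H^jD(L)\to H^jD(L_\infty)$ is surjective for all $j$.
\end{proposition}

\begin{proof}
We use induction on $j$. Suppose that the map is surjective in degrees
$b<j$. Then $T$ acts trivially on $H^bD(L_\infty)$ for $b<j$.

By Proposition~\ref{prop:T}(3), $\varphi$ acts on the spectral sequence of
Lemma~\ref{lem:ss}(2). For $b<j$ it acts on
\[ E_2^{a,b}=H^a(T;\F)\otimes H^bD(L_\infty) \]
by $(p^m)^*\otimes\varphi$. This is zero for $a>0$, since $(p^m)^*$ kills
$\Hom(T,\mathbb G_a)$. Only the columns $0\le a\le n-1$ occur. So
$\varphi^{n-1}$ kills the kernel of $H^bD(L)\to H^bD(L_\infty)$ for every
$b\le j$. By the long exact sequence and the induction hypothesis,
$\varphi^{n-1}$ kills $H^b(D(L_\infty)/D(L))$ for $b<j$.

Now fix $U$ and put $c=j(n-1)$. By Lemma~\ref{lem:ss}(1), $\varphi^c$ kills
$H^{j-1}(D(L_\infty^U)/D(L^U))$. This group surjects onto the kernel of
\[ H^jD(L^U)\longrightarrow H^jD(L_\infty^U). \]
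By Lemma~\ref{lem:D} and (\ref{eq:loc}), the displayed map is the
localization $\cS(Q_U^j)\to\cS(Q_U^j)[\varphi^{-1}]$. Hence
$\ker\varphi^{c+1}=\ker\varphi^c$ on $\cS(Q_U^j)$, and the localization is
surjective by Lemmas~\ref{lem:Qloc} and \ref{lem:fitting}. The direct limit
over $U$ completes the induction.
\end{proof}

Let $\tau\in H_c^{n-1}(G;L)$ be the image under $\theta$ of a generator of
$H^{n-1}(T;\F)$. For $n=1$ we take $\tau=1$.

\begin{lemma}\label{lem:transfer}
There is an $\F$-linear $G$-equivariant map $\psi:L\to L$ such that
\[ \psi(x\,\varphi(y))=\psi(x)\,y,\qquad \psi(\tau)=\tau. \]
For all small $U$, it restricts to a continuous map $L^U\to L^U$.
\end{lemma}

\begin{proof}
Let $T'=p^mT=\ker(T\to T_1)$, and let $\nu$ span the $T_1$-invariants of
$A_1$. For a $T$-module $N$, the element $\nu$ gives a natural map
$N^{T'}\to N^T$. If $N$ is injective, this map is surjective, because
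$N^{T'}$ is then a summand of a free $A_1$-module. Injective $T$-modules
remain injective over $T'$, so we get a natural transformation
$\nu:H^*(T';-)\to H^*(T;-)$. An injective resolution of length $n-1$ shows
that
\[ \nu:H^{n-1}(T';\F)\longrightarrow H^{n-1}(T;\F) \]
is surjective. Both sides are one-dimensional, since $T'\cong T$.

By Proposition~\ref{prop:T}(3), $\varphi$ identifies the action of $T'$ on
$L_\infty$ with that of $T$. Therefore
$H^*(T';C(L_\infty))=H_c^*(G;L_1)$, and the image of $H^{n-1}(T';\F)$ in
this group is spanned by $\varphi^{-1}\tau$. By naturality for
$\F\to C(L_\infty)$, the $L$-linear map $\nu:L_1\to L$ sends
$\varphi^{-1}\tau$ to $c\tau$ for some $c\in\F^\times$. Put
$\psi=c^{-1}\nu\varphi^{-1}$. The last assertion follows from
Proposition~\ref{prop:T}(1).
\end{proof}

\begin{proposition}\label{prop:finite}
The group $Q_U^j$ is finite for all $U$ and $j$.
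\end{proposition}

\begin{proof}
We first show that $\tau$ annihilates $H^*D(L)$. Take $U$ so small that
$\psi$ preserves $M=L^U$ and that $\tau$ comes from a $\psi$-invariant
class in $H_c^{n-1}(G;M)$. For a uniformizer $\varpi$ of $M$ we have
$\psi(\varpi^{-qi}x)=\varpi^{-i}\psi(x)$. So $\psi$ preserves all
sufficiently large fractional ideals. Choose one, $\fa$, so large that our
class comes from a $\psi$-invariant class $\tau\in H_c^{n-1}(G;\fa)$.

The pairing $\fa\times M/\m\to M/\fa$ defines a cup product
\[ Q_U^j\longrightarrow H_c^{j+n-1}(G;M/\fa),\qquad x\mapsto\tau x. \]
By Lemma~\ref{lem:transfer},
\[ \tau x=\psi^r(\tau\cdot\varphi^rx)\qquad(r\ge0). \]
Thus the cup product kills the $\varphi$-power torsion, and it has finite
image by Lemma~\ref{lem:Qloc}. By Lemma~\ref{lem:D}, $\tau$ acts as zero on
$H^*D(M)$. Since $U$ is arbitrarily small, it acts as zero on $H^*D(L)$.

By Proposition~\ref{prop:onto} and Corollary~\ref{cor:LH}, however,
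$H^*D(L)$ is a free module over $H^*(T;\F)$. So $H^*D(L)=0$. By
Lemma~\ref{lem:ss}(1), $\cS(Q_U^j)=H^jD(L^U)=0$ for every $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
Take $U$ so small that $\omega$ is defined over $M=L^U$. The pairing
$(x,y)\mapsto\mathrm{res}(xy\omega)$ is perfect and $G$-invariant. It
identifies the continuous dual of the compact module $\m_M$ with
$M/\mathfrak b$ for a fractional ideal $\mathfrak b$. Hence
$\Tor_j^{\F\power{G}}(\F,\m_M)$ is dual to $H_c^j(G;M/\mathfrak b)$. The
latter is finite by Proposition~\ref{prop:finite}, since $M/\mathfrak b$
and $M/\m$ differ by a finite module. By Lemma~\ref{lem:duality}(1),
$H_c^j(G;\m_M)$ is finite.

As in the proof of Lemma~\ref{lem:mhat}, this group is an
$\F\power{s}$-module with $s=\varphi$. Being finite, it is killed by a
power of $\varphi$. Inverting $\varphi$ and taking the limit over $U$ gives
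$H_c^*(G;\m_{L_\infty})=0$. So
$H_c^*(G;L_\infty)\cong H_c^*(G;L_\infty/\m)$, and we conclude by
Lemma~\ref{lem:mhat}.
\end{proof}

\section{The cohomology group $H_c^*(G;L)$}\label{sec:L}

In this section we prove Theorem~B and draw its consequences for $S_{n+1}$.

We need an explicit form of $\theta$ in degree one. Let
$f\in\Hom(T,\mathbb G_a)$. Since $H^1(T;L_\infty)=0$, there is an element
$y\in L_\infty$ with $t\cdot y=y+f(t)$. Up to sign, $\theta(f)$ is the
class of the cocycle $g\mapsto gy-y$ on $G$. By
Proposition~\ref{prop:T}(2),
\begin{equation}\label{eq:y}
 t\cdot gy=gy+\kappa(g)f(t)\qquad(g\in S_{n+1}).
\end{equation}

\begin{theorem}[Theorem~B]\label{thm:B}
We have $H_c^*(G;L)=\Lambda_\F(x_1,\ldots,x_{n-1},e)$ with $|x_i|=1$ and
$|e|=n+1$. The group $S_{n+1}$ acts on the $x_i$ by $\kappa$ and on $e$ by
$\kappa^{-n}$.
\end{theorem}

\begin{proof}
By Theorems~\ref{thm:BMR} and \ref{thm:decomp}, the group
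$H_c^j(G;L_\infty)=H_c^j(G;L)[\varphi^{-1}]$ is finite. The image of
$H_c^j(G;L)$ in it is stable under $\varphi$, hence under $\varphi^{-1}$,
and so is the whole group. By Corollary~\ref{cor:LH}, $H_c^*(G;L)$ is free
over $H^*(T;\F)$ on $1$ and a class $e$ of degree $n+1$. Let the $x_i$ be
the images of a basis of $H^1(T;\F)$. The cohomology vanishes above degree
$2n$, so $e^2=0$. This gives the ring structure.

By (\ref{eq:y}), $S_{n+1}$ acts on the $x_i$ by $\kappa$. The line
$H_c^{n+1}(G;L)=\F e$ maps isomorphically to $H_c^{n+1}(G;\hL)$. So
$S_{n+1}$ acts on it by a character $\eta$ that factors through
$\mathbb F_p^\times$. For $p=2$ there is nothing more to prove.

Let $p$ be odd. The character $\eta$ is determined in \cite{BMR}, but we
need its sign relative to $\kappa$, and we find it by duality. Take $U$
uniform and so small that $\omega$ is defined over $L^U$. Put
$N=L^U\omega$. The group $U$ has cohomological dimension $n^2$. By
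Lemma~\ref{lem:ss}(1), $H_c^j(G;N)=0$ for $j>d=n^2+2n$, and
\[ H_c^d(G;N)=H_c^{n^2}(U;H_c^{2n}(G;L))\otimes\F\omega. \]
Since $H_c^{2n}(G;L)$ is spanned by $x_1\cdots x_{n-1}e$, the group
$S_{n+1}$ acts here by the character $\kappa^{n-1}\eta\kappa$. By
Lemma~\ref{lem:duality}(2),
\[ H_c^d(G;N)^{\mu_{p-1}}=H_c^d(\tG;N)
   \cong\F\otimes_{\F\power{\tG}}N. \]
The right side is nonzero, because the residue maps it onto $\F$. Hence
$\kappa^n\eta=1$.
\end{proof}

For odd $p$, put $\rho=\sum_{j\ge0}\binom{n}{j(p-1)}$. Note that $\rho=1$
if and only if $p\ge n+2$.

\begin{corollary}\label{cor:odd}
Let $p$ be odd. The Poincar\'e series of $H_c^*(\tG;L)$ is
\[ \sum_{\substack{0\le j\le n-1\\ p-1\mid j}}\binom{n-1}{j}t^j
   +\sum_{\substack{1\le j\le n\\ p-1\mid j}}\binom{n-1}{j-1}t^{2n+1-j}. \]
The total dimension is $\rho$, no two consecutive degrees occur, and
$S_{n+1}$ acts trivially. The Poincar\'e series of $H_c^*(S_{n+1};L)$ is
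$1+t$ times the above. If $p\ge n+2$, then
$H_c^*(S_{n+1};L)=\Lambda_\F(\zeta)$.
\end{corollary}

\begin{proof}
Take $\mu_{p-1}$-invariants in Theorem~\ref{thm:B}. A product of $j$ of the
$x_i$ has character $\kappa^j$. A product of $e$ with $n-j$ of the $x_i$
has character $\kappa^{-j}$ and degree $2n+1-j$. The first sum involves
even degrees less than $n$, and the second odd degrees greater than $n$.
The last two assertions follow from the Hochschild--Serre spectral sequence
for $S_{n+1}/\tG=\Z_p$.
\end{proof}

\begin{corollary}\label{cor:two}
Let $p=2$, and let $\epsilon\in H_c^1(S_{n+1};\mathbb F_2)$ be the
reduction of $\det$ modulo $4$. Then $\epsilon^2\ne0$ in
$H_c^2(S_{n+1};L)$.
\end{corollary}

\begin{proof}
Here $\kappa=1$. By (\ref{eq:y}), $gy-y\in L$ for all $g\in S_{n+1}$. So
$H_c^1(S_{n+1};L)\to H_c^1(G;L)$ is surjective. By the five term exact
sequence, the inflation $H_c^2(\Z_2^\times;\F)\to H_c^2(S_{n+1};L)$ is
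injective. The class $\epsilon^2$ is nonzero on
$\{\pm1\}\subset\Z_2^\times$.
\end{proof}

\section{Comparison of $\B^*(X)$ and $E_n^*(X)$}\label{sec:B}

In this section we lift the preceding results to characteristic zero.

We recall the following from \cite[\S4]{Torii2}. Let
$\mathbb A^0=E_{n+1}^0[u_n^{-1}]^\wedge_{I_n}$, and let $\B^0_U$ be the
finite \'etale $\mathbb A^0$-algebra lifting $L^U$. Then $\B^0$ is the
$I_n$-adic completion of $\bigcup_U\B^0_U$. There is a flat map
$E_n^0\to\B^0$ with $S_{n+1}$-invariant image, and the maximal ideal of
$E_n^0$ generates $I_n\B^0$. We denote this maximal ideal by $I_n$ too. For
a spectrum $X$,
\[ \B^*(X)=\varprojlim_\lambda\ \B^0\otimes_{E_n^0}E_n^*(X_\lambda),
   \qquad E_n^*(X)=\varprojlim_\lambda E_n^*(X_\lambda), \]
where $X_\lambda$ runs over the finite spectra mapping to $X$. The group
$S_{n+1}$ acts only on the factor $\B^0$.

Topologize $\mathbb A^0/I_n^r$ so that $E_{n+1}^0/I_n^r$ is a compact open
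subring, and give finite modules over it the induced topology. By Hensel's
lemma, the action of $S_{n+1}$ on $\B^0_U/I_n^r$ is continuous. For a
closed subgroup $H\subset S_{n+1}$, we define
\begin{align*}
 C^s(H;\B^0)&=\varprojlim_r\varinjlim_U\Map_c(H^s,\B^0_U/I_n^r),\\
 C^s(H;\B^*(X))&=\varprojlim_\lambda\
      C^s(H;\B^0)\otimes_{E_n^0}E_n^*(X_\lambda).
\end{align*}
The cohomology of the second complex is $H_c^*(H;\B^*(X))$. In degree zero
it is the module of invariants studied in \cite{Torii2}.

The functor $\Map_c(H^s,-)$ is exact on finite $\mathbb A^0/I_n^r$-modules.
So the $r$th term of the first limit is flat over $\B^0/I_n^r$, hence over
$E_n^0/I_n^r$, and it reduces to the preceding term. It follows that
$C^s(H;\B^0)$ is \emph{pro-free} over $E_n^0$, that is, the completion of a
free module, and that
\[ C^\bullet(H;\B^0)/I_n=C^\bullet(H;L). \]

\begin{lemma}\label{lem:minimal}
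Let $C$ be a complex of pro-free $E_n^0$-modules such that each
$H^s(C/I_n)$ is finite. Then $C$ is homotopy equivalent to a complex $F$ of
finite free modules with $F^s/I_n=H^s(C/I_n)$. In particular, if no two
consecutive groups $H^s(C/I_n)$ are nonzero, then $F$ has zero
differential.
\end{lemma}

\begin{proof}
Write $C^s/I_n=B^s\oplus H^s\oplus V^s$, where $B^s$ consists of the
boundaries, $B^s\oplus H^s$ of the cycles, and the differential maps $V^s$
isomorphically to $B^{s+1}$. Lift bases of $H^s$ and $V^s$ to $C^s$. Use
the differentials of the latter lifts to lift a basis of $B^{s+1}$. In a
pro-free module, lifts of a basis modulo $I_n$ form a topological basis
\cite[Appendix~A]{HS}. So the lifts for $V$ and $B$ span a contractible,
degreewise split subcomplex. Let $F$ be the quotient.
\end{proof}

\begin{theorem}[Theorem~A]\label{thm:A}
\leavevmode
\begin{enumerate}
\item Let $p$ be odd. Then
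$\mathcal H^*=H_c^*(G;\B^0)=\Lambda_{E_n^0}(x_1,\ldots,x_{n-1},e)$, with
$|x_i|=1$ and $|e|=n+1$. For every spectrum $X$, the natural
$G_n$-equivariant map
\[ \mathcal H^*\otimes_{E_n^0}E_n^*(X)\longrightarrow H_c^*(G;\B^*(X)) \]
is an isomorphism.
\item For any $p$, the map
$\Lambda(\zeta)\otimes E_n^*(X)\to H_c^*(S_{n+1};\B^*(X))$
is an isomorphism for all $X$ if and only if $p\ge n+2$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The Teichm\"uller subgroup $\mu_{p^{n+1}-1}\subset S_{n+1}$ acts on
$C=C^\bullet(G;\B^0)$ and splits it into eigenspaces. The character
$\kappa$ is nontrivial on this subgroup. By Theorem~\ref{thm:B}, the
characters of two consecutive nonzero groups $H^s(C/I_n)$ differ by
$\kappa$. So the last sentence of Lemma~\ref{lem:minimal} applies to each
eigenspace. Hence $C$ is homotopy equivalent to $\mathcal H^*$, which is
finite free with $\mathcal H^*/I_n=H_c^*(G;L)$.

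Lift the $x_i$ and $e$ to $\mathcal H^*$. The lifts square to zero, the
$x_i$ by graded commutativity and $e$ by its degree. Nakayama's lemma gives
the ring structure. The homotopy equivalence is preserved by tensoring with
$E_n^*(X_\lambda)$ and taking the limit over $\lambda$. This proves (1).

(2) Let $C'$ be the cone of the chain map
$E_n^0\{1,\zeta\}\to C^\bullet(S_{n+1};\B^0)$. By
Corollaries~\ref{cor:odd} and \ref{cor:two}, $C'/I_n$ is acyclic if and
only if $p\ge n+2$. In that case $C'$ is contractible by
Lemma~\ref{lem:minimal}, and we conclude as in (1). Conversely, if the map
is an isomorphism for $X=S^0$, then $C'$ is acyclic. The ideal $I_n$ is
generated by a sequence that is regular on each term of $C'$. So $C'/I_n$
is acyclic.
\end{proof}

\section{Comparison of $L_{K(n)}L_{K(n+1)}S^0$ and $L_{K(n)}S^0$}
\label{sec:top}

In this section we prove Theorem~C. The spectral sequences we use are
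variants of those in \cite{Torii3}.

Write $E=E_{n+1}$. Let $H=\Gamma\ltimes H_0$, where $H_0$ is $\tG$ or
$S_{n+1}$. We recall three facts on the homotopy fixed point spectra
$E^{hH}$ of Devinatz and Hopkins \cite{DH}.

First, $E^{hG_{n+1}}=L_{K(n+1)}S^0$. The half sphere is
$Y=E^{h(\Gamma\ltimes\tG)}$. If $\gamma\in S_{n+1}$ has $\zeta(\gamma)=1$,
there is a fibre sequence
\begin{equation}\label{eq:fibre}
 L_{K(n+1)}S^0\longrightarrow Y\xrightarrow{\ \gamma-1\ }Y.
\end{equation}

Second, the cosimplicial ring spectrum
$Y_H^s=L_{K(n+1)}(E^{hH}\wedge E^{\wedge(s+1)})$ has
\begin{equation}\label{eq:cosimplicial}
 \pi_*Y_H^s=\Map_c(G_{n+1}/H\times G_{n+1}^{s+1},\pi_*E)^{G_{n+1}}.
\end{equation}

Third, the tower of partial totalizations of $Y_H^\bullet$ is
pro-isomorphic to the constant tower $E^{hH}$. This is the descendability
of $L_{K(n+1)}S^0\to E$, a consequence of the Hopkins--Ravenel theorem
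\cite[\S3 and \S10]{Mathew}. So every exact functor $\cT$ from spectra to
spectra gives a spectral sequence
\begin{equation}\label{eq:descent}
 E_2^{s,t}=H^s(\pi_t\cT(Y_H^\bullet))\Longrightarrow\pi_{t-s}\cT(E^{hH}),
\end{equation}
which converges with a finite filtration.

Let $\K=E_n/I_n$. It is a finite wedge of suspensions of $K(n)$, with
$\K_*=\F[w^{\pm1}]$ and $|w|=-2$.

\begin{lemma}\label{lem:E2}
For $\cT=\K\wedge(-)$, we have $E_2^{s,t}=H_c^s(H_0;L)\otimes_\F\K_t$.
For $\cT=L_{K(n)}(E_n\wedge-)$, the groups $\pi_*\cT(Y_H^s)$ are even and
pro-free, and they reduce to $\K_*Y_H^s$ modulo $I_n$.
\end{lemma}

\begin{proof}
Put $Z=G_{n+1}/H\times G_{n+1}^s$. The ring $\pi_0Y_H^s=\Map_c(Z,E^0)$ is
flat over $E^0$, so $Y_H^s$ is even periodic and Landweber exact. Therefore
$E_n\wedge Y_H^s$ is even. Its $\pi_0$ is flat over $E_n^0$ and represents
the isomorphisms between the two formal groups. The $K(n)$-localization
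completes it at $I_n$. This proves the second assertion.

Modulo $I_n$ we obtain the ring of isomorphisms with $H_n$, namely
\[ \K_0Y_H^s=\F\otimes_{\mathbb F_p}L\otimes_R\Map_c(Z,R)
   =\varinjlim_U\Map_c(Z,\F\otimes_{\mathbb F_p}L^U). \]
The cosimplicial maps are determined by evaluation at the points of $Z$.
They are those of the cochain complex of $G_{n+1}$ with coefficients
coinduced from the $H$-module $\F\otimes_{\mathbb F_p}L$. This module is
$\prod_\Gamma L$, and is in turn coinduced from the $H_0$-module $L$. Apply
Shapiro's lemma.
\end{proof}

\begin{proposition}\label{prop:free}
For odd $p$, the module $\pi_*L_{K(n)}(E_n\wedge Y)$ is free of rank $\rho$
over $\pi_*E_n$.
\end{proposition}

\begin{proof}
Take $H_0=\tG$ and $\cT=L_{K(n)}(E_n\wedge-)$. By Lemma~\ref{lem:E2},
Corollary~\ref{cor:odd} and Lemma~\ref{lem:minimal}, the $E_2$-term of
(\ref{eq:descent}) is free of rank $\rho$. We show by an Adams operation
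that the spectral sequence collapses.

The element $z=1+p$ is central in both $G_n$ and $G_{n+1}$. Let it act on
$E_n$, on $Y$ and on every factor $E$ at once. This gives a multiplicative
automorphism $\Psi$ of $\cT(Y_H^\bullet)$. On (\ref{eq:cosimplicial}), $z$
acts by simultaneous translation of the variables. Since $z$ is central and
the functions are equivariant, this is the action of $z$ on their values.
So $z$ fixes $\pi_0Y_H^s$ and $E_n^0$, and acts on the two formal groups by
the same $p$-adic scalar. That scalar commutes with all isomorphisms
between them. Hence $\Psi$ is the identity on $\pi_0\cT(Y_H^s)$, and it is
multiplication by $z^{\pm t}$ on $\pi_{2t}\cT(Y_H^s)$.

The even differentials vanish. Since $d_{2i+1}$ commutes with $\Psi$, it is
killed by $z^i-1\ne0$. The $E_2$-term is torsion free, so all differentials
vanish by induction on $i$.
\end{proof}

\begin{theorem}[Theorem~C]\label{thm:C}
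The conditions {\rm(a)} $p\ge n+2$, {\rm(b)} $S^0\to Y$ is a
$K(n)$-equivalence, and {\rm(c)}
$L_{K(n)}L_{K(n+1)}S^0\simeq L_{K(n)}(S^0\vee S^{-1})$ are equivalent. For
odd $p$, the module $\pi_*L_{K(n)}(E_n\wedge Y)$ is free of rank $\rho$.
\end{theorem}

\begin{proof}
The last sentence is Proposition~\ref{prop:free}. In the rest of the proof
we use (\ref{eq:descent}) with $\cT=\K\wedge(-)$.

Assume (a). By Corollary~\ref{cor:odd}, the $E_2$-term for $Y$ is
$\K_*\cdot1$. This gives (b).

Assume (b). Since $\gamma$ preserves the unit of $Y$, the map
$L_{K(n)}(\gamma-1)$ is null. So (\ref{eq:fibre}) gives (c).

It remains to show that (c) fails when $p\le n+1$. Condition (c) implies
that $\K_iL_{K(n+1)}S^0$ is one-dimensional over $\F$ for every $i$.

Suppose that $p$ is odd. By Proposition~\ref{prop:free}, $\K_*Y$ has rank
$\rho\ge2$ over $\K_*$. The edge map $\K_*Y\to E_2^{0,*}=\K_*$ splits off
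the unit $\gamma$-equivariantly. The complement is nonzero. By
Corollary~\ref{cor:odd}, $\gamma$ acts trivially on the $E_2$-term, so
$\gamma-1$ is nilpotent on this complement. Thus the kernel and cokernel of
$\gamma-1$ on $\K_*Y$ each have rank at least two. By (\ref{eq:fibre}),
$\K_*L_{K(n+1)}S^0$ has rank at least four, and (c) fails.

Suppose that $p=2$, and take $H=G_{n+1}$. Extend $\epsilon$ trivially on
$\Gamma$. Then $E'=E^{h\ker\epsilon}$ is a Galois extension of
$L_{K(n+1)}S^0$ with group $C_2$ \cite[Theorem~5.4.4]{Rognes}. Its Amitsur
complex is therefore the cobar complex $\Map(C_2^\bullet,E')$, and we
obtain cosimplicial maps
\[ \Map(C_2^\bullet,S^0)\longrightarrow\Map(C_2^\bullet,E')
   \longrightarrow Y_H^\bullet. \]
They induce a map from the Atiyah--Hirzebruch spectral sequence for
$\K^*(BC_2)$ to (\ref{eq:descent}), given by inflation on $E_2$-terms. The
generator of $H^2(BC_2;\mathbb F_2)$ is the first Chern class of a complex
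line bundle, so it is a permanent cycle. Its image
$\epsilon^2\in E_2^{2,0}$ is nonzero by Corollary~\ref{cor:two}. It is not
a boundary, because $d_2=0$. Together with the permanent cycle
$w\in E_2^{0,-2}$, it shows that $\K_{-2}L_{K(n+1)}S^0$ has dimension at
least two. So (c) fails.
\end{proof}

\begin{remark}
Take $p=n=3$. Then $H_c^*(\tG;\hL)=\F$, and the right side of
(\ref{eq:csc}) is a retract of the left side by \cite{BMR}. Nevertheless
$H_c^*(\tG;L)$ has the basis $1$, $x_1x_2$, $x_1e$, $x_2e$, and
(\ref{eq:csc}) is false. So the completed field does not detect every
obstruction to chromatic splitting in coheight one.
\end{remark}

\begin{remark}
We have not determined the $E_n^0$-module $H_c^*(G;\B^0)$ for $p=2$. Nor
have we determined the homotopy type of $L_{K(n)}L_{K(n+1)}S^0$ when
$p\le n+1$.
\end{remark}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{BMR}
T.~Barthel, L.~Mann, R.~Ray, T.~M.~Schlank, A.~Senger, J.~Weinstein and
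X.~Zhou, On the chromatic splitting conjecture in coheight~1,
arXiv:2611.27879.

\bibitem{Beaudry}
A.~Beaudry, The chromatic splitting conjecture at $n=p=2$,
Geom. Topol. 21 (2017), 3213--3230.

\bibitem{BGH}
A.~Beaudry, P.~G.~Goerss and H.-W.~Henn, Chromatic splitting for the
$K(2)$-local sphere at $p=2$, Geom. Topol. 26 (2022), 377--476.

\bibitem{BCR}
D.~J.~Benson, J.~F.~Carlson and G.~R.~Robinson, On the vanishing of group
cohomology, J. Algebra 131 (1990), 40--73.

\bibitem{BBM}
P.~Berthelot, L.~Breen and W.~Messing, Th\'eorie de Dieudonn\'e
cristalline~II, Lecture Notes in Math. 930, Springer, 1982.

\bibitem{DH}
E.~S.~Devinatz and M.~J.~Hopkins, Homotopy fixed point spectra for closed
subgroups of the Morava stabilizer groups, Topology 43 (2004), 1--47.

\bibitem{GHM}
P.~G.~Goerss, H.-W.~Henn and M.~Mahowald, The rational homotopy of the
$K(2)$-local sphere and the chromatic splitting conjecture for the prime 3
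and level 2, Doc. Math. 19 (2014), 1271--1290.

\bibitem{Gross}
B.~H.~Gross, Ramification in $p$-adic Lie extensions,
Ast\'erisque 65 (1979), 81--102.

\bibitem{Hovey}
M.~Hovey, Bousfield localization functors and Hopkins' chromatic splitting
conjecture, Contemp. Math. 181 (1995), 225--250.

\bibitem{HS}
M.~Hovey and N.~P.~Strickland, Morava $K$-theories and localisation,
Mem. Amer. Math. Soc. 139 (1999), no.~666.

\bibitem{Lazard}
M.~Lazard, Groupes analytiques $p$-adiques,
Publ. Math. IH\'ES 26 (1965).

\bibitem{Mathew}
A.~Mathew, The Galois group of a stable homotopy theory,
Adv. Math. 291 (2016), 403--541.

\bibitem{O1}
OpenAI, Filtered chromatic splitting at generic primes,
preprint, September 2026, github.com/openai/math.

\bibitem{O2}
OpenAI, Failure of finite assembly for a chromatic overlap at the prime
three, preprint, September 2026, github.com/openai/math.

\bibitem{O3}
OpenAI, Counterexamples to weak chromatic splitting: sphere kernels and
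descent exponents, preprint, September 2026, github.com/openai/math.

\bibitem{Rognes}
J.~Rognes, Galois extensions of structured ring spectra,
Mem. Amer. Math. Soc. 192 (2008), no.~898.

\bibitem{SY}
K.~Shimomura and A.~Yabe, The homotopy groups $\pi_*(L_2S^0)$,
Topology 34 (1995), 261--289.

\bibitem{SW}
P.~Symonds and T.~Weigel, Cohomology of $p$-adic analytic groups, in New
horizons in pro-$p$ groups, Progr. Math. 184, Birkh\"auser, 2000, 349--410.

\bibitem{Torii1}
T.~Torii, On degeneration of one-dimensional formal group laws and
applications to stable homotopy theory,
Amer. J. Math. 125 (2003), 1037--1077.

\bibitem{Torii2}
T.~Torii, Comparison of Morava $E$-theories,
Math. Z. 266 (2010), 933--951; arXiv:0901.3396.

\bibitem{Torii3}
T.~Torii, $K(n)$-localization of the $K(n+1)$-local $E_{n+1}$-Adams
spectral sequences, Pacific J. Math. 250 (2011), 439--471.

\end{thebibliography}
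}

\end{document}
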